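\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}

\title[Nontrapping estimates for polyhedra]
{Nontrapping estimates and geometric control for polyhedra in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet or Neumann Laplacian $H$ on a polyhedral domain in
$\R^3$. For an exterior domain we prove the sharp resolvent bound
$\|\chi(H-\lambda^2-i0)^{-1}\chi\|\lesssim\lambda^{-1}$, assuming only that the
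rays of geometrical optics escape. Diffracted rays may be trapped, and the edges
and vertices need not be in general position. The result covers every starshaped
polyhedron with Neumann conditions.

For a bounded polyhedron we prove the corresponding observability estimate, under
a geometric control condition which again ignores diffracted rays.
\end{abstract}
\maketitle

\section{Introduction}

We consider the Helmholtz equation
\[
 -\Delta u-\lambda^2u=f
\]
at high frequency in a \emph{polyhedral domain} $\Omega\subset\R^3$. By this we
mean a connected open set whose boundary is compact, Lipschitz, and a finite union
of plane polygons. The domain may be bounded or exterior. We write $H\ge0$ for the
Dirichlet or the Neumann Laplacian, with form domain $H^1_0(\Omega)$ or
$H^1(\Omega)$.

Outside a smooth obstacle which traps no ray one has
\begin{equation}\label{eq:res}
 \|\chi(H-\lambda^2-i0)^{-1}\chi\|_{L^2\to L^2}\le C\lambda^{-1},
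 \qquad\lambda\ge1,\quad\chi\in C_c^\infty(\R^3),
\end{equation}
see \cite{Vai,MS,Bu}. Edges and vertices diffract, and may send a singularity back
where it came from. If diffracted rays are counted, every polyhedron is trapping.
The problem is whether \eqref{eq:res} holds as soon as the nondiffracted, or
\emph{geometric}, rays escape. We prove:
\begin{enumerate}
\item the bound \eqref{eq:res} outside any polyhedron which traps no geometric
ray, with the resulting local energy and smoothing estimates;
\item an observability estimate in a bounded polyhedron, from any open set that
meets all geometric rays.
\end{enumerate}

In the plane, \eqref{eq:res} is due to Baskin and Wunsch \cite{BW}, for
nontrapping polygons with no three vertices on a geometric ray. It is a main
ingredient of the Strichartz estimates in \cite{BMW}. In three dimensions,
Morawetz multipliers give \eqref{eq:res} for starshaped Dirichlet obstacles
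\cite{Mo,CM} and for some related classes, but the boundary terms they produce
have no sign under Neumann conditions. As far as we know, the Neumann bound was
open even outside a cube.

Propagation of singularities at corners, along all rays including the diffracted
ones, was proved by Lebeau \cite{Le} and Vasy \cite{Va}. Melrose, Vasy and Wunsch
\cite{MW,MVW1,MVW2} showed that diffracted waves are weaker than incident ones
under a nonfocusing hypothesis. The geometric control condition for smooth
domains is due to Bardos, Lebeau and Rauch \cite{BLR}. For convex polyhedra,
eigenfunctions are known to be observable from a neighbourhood of all the edges
\cite{CGM}.

We use several known ideas: the argument by contradiction with defect measures
\cite{Bu}; the description of diffraction on a cone by the operator $e^{i\pi\nu}$
\cite{CT}; and the principle, central in \cite{MW,BW}, that a wave must focus on
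the singular set in order to be strongly diffracted. The new point is that a
trapped quasimode cannot focus, since its defect measure is forced onto countably
many rays. We now give precise statements.

\subsection{Geometric rays}

Let $X$ be the double of $\overline\Omega$ across its boundary, and let $X_0$ be
$X$ without its edges and vertices. Edges are taken without their endpoints. The
space $X_0$ is a flat manifold, whose geodesics project to billiard trajectories.

Near a point of an edge, $X$ is isometric to $\R\times C(S)$, where $C(S)$ is the
cone over a circle $S$ of length twice the dihedral angle. We use coordinates
$(z,r,\theta)$ there and call $\theta$ the azimuth. Near a vertex, $X$ is a cone
$C(Y)$ with coordinates $(r,y)$. Here $Y$ is a closed spherical surface, with one
conical point for each edge at the vertex.

A \emph{geometric ray} is a curve in $X$ of unit speed which is a geodesic in
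$X_0$ and obeys the following rules.
\begin{itemize}
\item[(E)] If it reaches an edge transversally from the azimuth $\theta$, it
leaves at the azimuth $\theta+\pi$ or $\theta-\pi$, with the same $z$-velocity.
If it runs along an edge, it follows the edge up to the next vertex.
\item[(V)] If it reaches a vertex along the half-line over $y_-\in Y$, it leaves
along a half-line over $y_+$ with $(y_-,y_+)\in\G$.
\end{itemize}
To define $\G$, take the complete rays in $C(Y)$ which miss the vertex and obey
(E). Each projects to a path of length $\pi$ in $Y$. Then $\G\subset Y\times Y$ is
the closure of the set of pairs of endpoints of these paths.

Thus a geometric ray does at a singular point what nearby rays do in the limit.
The reverse of a geometric ray is geometric. We use the same name for projections
to $\overline\Omega$.

\subsection{Exterior domains}

We call an exterior domain \emph{nontrapping} if every geometric ray
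$[0,\infty)\to\overline\Omega$ is unbounded.

\begin{theorem}[Resolvent estimate]\label{the:1}
Let $\Omega\subset\R^3$ be a nontrapping exterior polyhedral domain. Then
\eqref{eq:res} holds for Dirichlet and for Neumann boundary conditions.
\end{theorem}

\begin{corollary}[Local energy and smoothing]\label{cor:1}
Under the same assumptions, if $f=\one_{[1,\infty)}(H)f$, then
\[
 \int_\R\|\chi e^{-it\sqrt H}f\|_{L^2}^2\,dt
 +\int_\R\|\chi H^{1/4}e^{-itH}f\|_{L^2}^2\,dt\lesssim\|f\|_{L^2}^2 .
\]
\end{corollary}

\begin{proposition}[Examples]\label{pro:ex}
The exterior of any starshaped polyhedron is nontrapping. So is the exterior of
the two cubes $[-2,-1]^3\cup[1,2]^3$.
\end{proposition}

In the second example the segment between the two nearest vertices is a trapped
diffracted ray, which causes no loss.

\subsection{Bounded domains}

\begin{theorem}[Geometric control]\label{the:2}
Let $\Omega\subset\R^3$ be a bounded polyhedral domain. Let $\omega$ be a
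relatively open subset of $\overline\Omega$ which meets every geometric ray
$[0,\infty)\to\overline\Omega$. Then there are $C,\lambda_0$ such that, for
either boundary condition,
\[
 \|u\|_{L^2(\Omega)}\le
 C\lambda^{-1}\|(H-\lambda^2)u\|_{L^2(\Omega)}+C\|u\|_{L^2(\omega)},
 \qquad u\in D(H),\quad\lambda\ge\lambda_0 .
\]
\end{theorem}

This is the resolvent condition from which exact observability of the wave and
Schr\"odinger equations is usually derived, see \cite{BZ,Mi}. The set $\omega$
need not contain any edge or vertex.

Both theorems follow from one statement on $X$. There $H$ denotes the Friedrichs
Laplacian. The odd (Dirichlet) or even (Neumann) extension of a solution on
$\Omega$ is a weak $H^1_{loc}$ solution on $X$.

\begin{theorem}[Quasimodes]\label{the:3}
Let $\omega\subset X$ be an open set with compact complement which meets every
geometric ray $[0,\infty)\to X$. Let $h\to0$ along a sequence, and let
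$u_h\in H^1_{loc}(X)$ be bounded in $L^2_{loc}(X)$, with
\[
 h^{-1}(h^2H-1)u_h\to0\ \text{ in }L^2_{loc}(X),\qquad
 u_h\to0\ \text{ in }L^2_{loc}(\omega).
\]
Then $u_h\to0$ in $L^2_{loc}(X)$.
\end{theorem}

\begin{remark}
Our conditions on the rays are sufficient. We do not claim that they are
necessary for rays which meet the singular set. The proof is three dimensional,
because Lemma \ref{lem:rays}(ii) fails in $\R^4$.
\end{remark}

\section{Notation and preliminary results}

By a \emph{model} we mean one of the spaces $\R\times C(S)$ or $C(Y)$. We write
$H$ for the Friedrichs Laplacian on any of our spaces, and $X_0$ for its regular
part. We pass to subsequences of $h\to0$ without comment. Unlabelled norms are
$L^2$ norms.

\subsection{Counting rays}

\begin{lemma}\label{lem:rays}
\begin{itemize}
\item[(i)] A geometric ray makes finitely many passages through edges and
vertices in a bounded time. A ray in $C(Y)$ which misses the vertex makes
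finitely many in all.
\item[(ii)] Fix a point $p$ of an edge and $0<|\zeta|<1$. Of the geodesics of
$X_0$ leaving $p$ with $z$-velocity $\zeta$, only countably many reach an edge or
a vertex.
\item[(iii)] In $C(Y)$, statement (ii) also holds for $\zeta=0$. Moreover, for
$|\zeta|<1$, only countably many of these geodesics go to infinity with a
prescribed limiting direction $y\in Y$.
\item[(iv)] Fix $p\in X$. Only countably many directions at $p$ start a geometric
ray which reaches a vertex, or meets an edge at a right angle, after passing
through edges only.
\end{itemize}
\end{lemma}

\begin{proof}
Near any of its points $X$ is a cone with that point as apex. Rule (E) preserves
the radial velocity, so along a ray the distance $r$ to the apex satisfies
$r^2=d^2+(t-t_0)^2$. If $d=0$ the ray is radial. If $d>0$, its projection to the
cross section has speed $d/r^2$, hence length at most $\pi$. The projection covers
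at least a fixed distance between two passages. This proves (i).

A ray from $p$ which passes through edges only can be developed onto a straight
line in $\R^3$, by going round each edge on the side where the angle is $\pi$. Cut
the space into finitely many convex cells. There are countably many finite chains
of cells, so the possible developed images of edges and vertices lie in a
countable family of lines and points.

In (ii) the rays lie on a circular cone with apex $p$ which is not a plane, and at
most two of its generators meet a given line. If $\zeta=0$ they lie in the plane
through $p$ orthogonal to the edge. In $C(Y)$ every developed edge passes through
the vertex, which is not in this plane, so the conclusion is the same. A given
$y\in Y$ has countably many developed images, and each determines the direction of
the developed ray. This gives (iii). Finally, at most one half-line from $p$
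passes through another given point, or meets a given line orthogonally at a point
other than $p$. This gives (iv).
\end{proof}

\subsection{Propagation on cones}

Put $U(t)=e^{-ithH/2}$, and let $A_s$ be the closed $s$-neighbourhood of a set
$A$. A bounded sequence $f=(f_h)$ in $L^2$ \emph{concentrates} in a closed set $A$
if $\|\one_Bf_h\|\to0$ whenever $B$ has positive distance from $A$. We use the
same word for the spectral measure of a selfadjoint operator in the state $f_h$.
The statements of this subsection also hold for functions with values in a Hilbert
space.

The group $\cos(s\sqrt H)$ propagates with speed at most one \cite{CT,Si}.

\begin{lemma}\label{lem:speed}
Suppose that $h\sqrt H$ concentrates in $[0,R]$ for $f$. Then, for $R'>R$ and
$t\ne0$,
\[
 \|\one_AU(t)f\|\le\|\one_{A_{R'|t|}}f\|+o(1).
\]
\end{lemma}

\begin{proof}
Take an even $\psi\in C_c^\infty(-R',R')$ with $0\le\psi\le1$ and $\psi=1$ near
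$[0,R]$. Then $U(t)\psi(h\sqrt H)=\int k_h(s)\cos(s\sqrt H)\,ds$, where
\[
 k_h(s)=(2\pi h)^{-1}\int e^{i(s\sigma-t\sigma^2/2)/h}\psi(\sigma)\,d\sigma .
\]
Integration by parts gives $\int_{|s|\ge R'|t|}|k_h|\,ds=O(h)$, and finite speed
of propagation concludes the proof.
\end{proof}

On the cone $C(S)$ or $C(Y)$, of dimension $m=2$ or $3$, let
$\nu=(-\Delta'+(m-2)^2/4)^{1/2}$, where $\Delta'$ is the Laplacian of the cross
section. The operator $\cos(s\nu)$ also has speed at most one. Hence
$\|[\cos(s\nu),g]\|\lesssim|s|\Lip(g)$, as one sees by cutting the range of $g$
into intervals of length $|s|\Lip(g)$. By Fourier inversion, for even
$\psi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:comm}
 \|[\psi(\nu/L),g]\|\le C_\psi L^{-1}\Lip(g).
\end{equation}

Define the unitary operators
\[
 \F_\pm f(r)=e^{\mp i\pi(\nu+1)/2}\,h^{-1}\int_0^\infty
 (rr')^{1-m/2}J_\nu(rr'/h)f(r')\,r'^{\,m-1}dr'.
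\]
They commute with $\nu$, interchange $h^2H$ and $r^2$, and satisfy
\begin{equation}\label{eq:S}
 \F_-=-e^{i\pi\nu}\F_+ .
\end{equation}
Separation of variables and Weber's integral give the usual formula (see
\cite{CT,Fo})
\begin{equation}\label{eq:fact}
 U(t)f(r,\cdot)=|t|^{-m/2}e^{ir^2/2th}\,
 \F_\pm\bigl(e^{ir^2/2th}f\bigr)(r/|t|,\cdot),\qquad\pm t>0 .
\end{equation}
Since $\F_\pm e^{ir^2/2th}=U(-1/t)\F_\pm$, Lemma \ref{lem:speed}, applied in both
directions of time, yields the following.

\begin{lemma}\label{lem:far}
Suppose that $f$ concentrates in $\{r\le R\}$. Then, for $R'>R$ and $\pm t>0$,
\[
 \|\one_{|t|A}U(t)f\|\le\|\one_{A_{R'/|t|}}\F_\pm f\|+o(1),\qquad
 \|\one_A\F_\pm f\|\le\|\one_{(|t|A)_{R'}}U(t)f\|+o(1).
\]
Here $|t|A$ is the dilate of $A$ in the cone.
\end{lemma}

On $\R\times C(S)$ we have $H=-\partial_z^2+H_C$. We apply these lemmas to $H_C$,
regarding $L^2(\R_z)$ as the space of values.

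\subsection{Waves and their measures}

A \emph{wave} on an open subset of $X$ or of a model is a sequence
$u=(u_h(t))$ with values in $H^1_{loc}$, bounded in $L^2_{loc}$, such that
\[
 (h^2H-1)u_h\to0,\qquad h^{-1}(ih\partial_t-\tfrac12h^2H)u_h\to0
 \qquad\text{in }L^2_{loc}.
\]
All of this is required locally uniformly in $t$. Then $h\nabla u_h$ is bounded in
$L^2_{loc}$. For a quasimode as in Theorem \ref{the:3}, $e^{-it/2h}u_h$ is a wave.
A \emph{model wave} is a wave $w(t)=U(t)w(0)$ on a whole model, where $w(0)$ is
bounded in $L^2$, concentrates in a compact set, and $(h^2H-1)w(0)\to0$ in $L^2$.
Conjugation combined with time reversal preserves both classes.

To a wave we attach measures $\mu_t$ on the disjoint union of $T^*X_0$, the
cotangent bundles $T^*E$ of the edges, and the vertices.
\begin{itemize}
\item On $T^*X_0$, $\mu_t$ is the semiclassical defect measure. It is carried by
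$|\xi|=1$ and transported by the geodesic flow \cite[Ch.~5]{Zw}. We denote its
support in $T^*X_0$ by $\Sigma_t$.
\item Near an edge, the limits of $\langle a(z,hD_z)\varphi(r)u_h,u_h\rangle$
define a measure in $(z,\zeta,r)$. Its restriction to $r=0$ is $\mu_t$ on $T^*E$.
\item At a vertex, $\mu_t$ is the atom of the weak limit of $|u_h|^2$.
\end{itemize}
The expectations of the test operators are equicontinuous in $t$, so one
subsequence serves for all $t$. Since $h\nabla u_h$ is locally bounded, $\mu_t$
projects onto the weak limit of $|u_h(t)|^2$.

If $w$ is a second wave, concentrating in a compact set, we write $\langle
w,u\rangle$ for the pairing after inserting a cutoff equal to one near that set.
Polarization and the Cauchy--Schwarz inequality give, for any Borel set $A$,
\begin{equation}\label{eq:CS}
 \limsup|\langle w(t),u(t)\rangle|\le
 \mu^w_t(A)^{1/2}\mu^u_t(A)^{1/2}+C\mu^w_t(A^c)^{1/2}.
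\end{equation}
In particular the pairing tends to zero if the two measures are mutually singular.

\begin{lemma}\label{lem:pair}
Let $u$ be a wave on an open set $O$ which is identified with part of a model.
\begin{itemize}
\item[(i)] If a model wave $w$ concentrates in a compact subset of $O$ for
$t_1\le t\le t_2$, then
$\langle w(t_1),u(t_1)\rangle-\langle w(t_2),u(t_2)\rangle\to0$.
\item[(ii)] Let $K$ be a vertex in $O$, or a compact subset of $T^*X_0$ or of one
$T^*E$ lying over $O$. Then there is a model wave $w$, with $w(t)$ supported in a
fixed compact set, such that $\mu^w_t=\one_K\mu^u_t$ and
$\langle w(t),u(t)\rangle\to\mu^u_t(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\chi$ is the cutoff, the time derivative of the pairing is
\[
 O\bigl(\|w\|_{L^2(\supp\nabla\chi)}+\|h\nabla w\|_{L^2(\supp\nabla\chi)}\bigr)+o(1).
\]
This tends to zero by Caccioppoli's inequality, which proves (i).

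For (ii), take properly supported test operators $B_k$ whose symbols decrease to
$\one_K$. These are pseudodifferential operators on $X_0$, operators
$a_k(z,hD_z)\varphi(kr)$ at an edge, and cutoffs $\varphi(kr)$ at a vertex. Here
$\varphi=1$ near $0$. For fixed $k$ we have $(h^2H-1)B_ku\to0$. Put
$w(t)=B_{k(h)}u(t)$, with $k(h)\to\infty$ slowly.
\end{proof}

It follows from (ii) and $H\ge-\partial_z^2$ that $|\zeta|\le1$ on the support of
$\mu_t$ in $T^*E$. A \emph{segment} is either a maximal orbit of the geodesic flow
in the unit cosphere bundle of $X_0$, or an oriented edge, that is, one of the
sets $\{\zeta=\pm1\}\subset T^*E$.

\begin{lemma}\label{lem:seg}
\begin{itemize}
\item[(i)] The measure $\mu_t$ is transported with unit speed along all segments,
including the oriented edges.
\item[(ii)] For all but countably many $t$, $\mu_t$ is carried by the union of the
segments.
\end{itemize}
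\end{lemma}

\begin{proof}
For (i), let $K$ be a compact arc of an oriented edge, and take $w$ from Lemma
\ref{lem:pair}(ii). For this wave $h\sqrt{H_C}$ concentrates at $0$. By Lemma
\ref{lem:speed} it remains on the edge, and by the free evolution in $z$ its
measure is translated. If the translate $K+s$ lies in the edge, Lemma
\ref{lem:pair}(i) and \eqref{eq:CS} give $\mu_t(K)\le\mu_{t+s}(K+s)$. Reversing
time gives equality.

For (ii), let $K$ be a vertex, or a small compact subset of
$\{|\zeta|<1\}\subset T^*E$. Let $t_1,\dots,t_N$ be distinct times in a short
interval, and let $w_k$ be given by Lemma \ref{lem:pair}(ii) at time $t_k$. At
that time $w_k$ concentrates at $r=0$, while the radial variable of
$\F_\pm w_k(t_k)$ concentrates in some interval $[\kappa,1]$ with $\kappa>0$. By
Lemma \ref{lem:far}, $w_k(t_l)$ concentrates away from $r=0$ for $l\ne k$. So the
$w_k$ are asymptotically orthogonal. Moreover $\|w_k\|^2$ and $\langle
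w_k,u\rangle$ both tend to $\mu_{t_k}(K)$. Bessel's inequality bounds
$\sum_k\mu_{t_k}(K)$ independently of $N$. Countably many such sets $K$ suffice.
\end{proof}

\section{Passage through an edge}

Rotations in $\theta$ act on the phase space near an edge. We say that a phase
point is \emph{aimed} at the edge if its angular momentum vanishes.

\begin{proposition}\label{pro:edge}
Let $u$ be a wave near a point $p$ of an edge, and let $\gamma$ be a ray leaving
$p$ transversally at time $0$. Let $\tau>0$ be so small that the ball
$B(p,10\tau)$ lies in the model and in the domain of $u$. Let $\Gamma$ be the
circle of phase points, at time $-\tau$, of the rays which reach $p$ at time $0$
with the same $z$-velocity as $\gamma$. Assume that
\begin{equation}\label{eq:NF}
 \text{near $\Gamma$, each rotation orbit of aimed points meets
 $\Sigma_{-\tau}$ in a countable set.}
\end{equation}
If $\gamma(\tau)\in\Sigma_\tau$, then $\Sigma_{-\tau}$ contains one of the points
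of $\Gamma$ which rule \textup{(E)} joins to $\gamma$.
\end{proposition}

\begin{proof}
Write $\gamma(s)=(s\zeta_0,s\kappa_0,\theta_0)$, with $\kappa_0>0$ and
$\zeta_0^2+\kappa_0^2=1$. Suppose that a neighbourhood $N_0$ of the points of
$\Gamma$ with azimuth $\theta_0\pm\pi$ misses $\Sigma_{-\tau}$.

Let $B$ be a pseudodifferential operator with compactly supported kernel, whose
symbol $b\ge0$ is positive at $\gamma(\tau)$ and supported within distance
$\epsilon$ of it. Let $w$ be the model wave with $w(\tau)=Bu(\tau)$. By Lemmas
\ref{lem:speed} and \ref{lem:pair},
\begin{equation}\label{eq:pos}
 \lim\langle w(-\tau),u(-\tau)\rangle=\int b\,d\mu_\tau>0 .
\end{equation}
We show that for small $\epsilon$ this limit is zero. Constants may depend on
$\tau$ and $\kappa_0$.

\emph{Step 1: localization near $\Gamma$.}
The sequence $v=e^{-ir^2/2\tau h}w(\tau)$ is compactly microlocalized in $T^*X_0$,
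in a set where the momentum orthogonal to the edge is $O(\epsilon)$. Hence
$\limsup\|(h^2H_C)^Nv\|\le C(C\epsilon)^{2N}$ for every $N$, and $h\sqrt{H_C}$
concentrates in $[0,C\epsilon]$ for $v$. By \eqref{eq:fact}, $w(0)$ concentrates
in $\{r\le C\epsilon\}$.

Lemma \ref{lem:far} with $t=\tau$ now shows that $\F_+w(0)$ concentrates within
$C\epsilon$ of the point $(\kappa_0,\theta_0)$. By \eqref{eq:S}, $\F_-w(0)$
concentrates within $C\epsilon$ of $\{r=\kappa_0\}$. The evolution in $z$ is free.
Using Lemma \ref{lem:far} again, we find that for $\tau\le s\le2\tau$ the function
$w(-s)$ concentrates within $C\epsilon$ of the circle
\[
 \{z=-s\zeta_0,\ r=s\kappa_0\}.
\]
The same holds for $\Psi w$ if $\Psi$ is any bounded function of $D_\theta$. A
geodesic of unit speed which stays within $C\epsilon$ of these circles for
$\tau\le s\le2\tau$ has $z$-velocity $\zeta_0+O(\epsilon)$ and angular momentum
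$O(\sqrt\epsilon)$. Therefore the measure of $\Psi w(-\tau)$ is supported within
$C\sqrt\epsilon$ of $\Gamma$.

\emph{Step 2: low angular frequencies.}
Let $\Pi_j$ be the projection on one Fourier mode in $\theta$. The measure of
$\Pi_jw(-\tau)$ is invariant under rotations. It is carried by aimed points,
because $hD_\theta\Pi_jw\to0$. By Step 1, \eqref{eq:NF} and Fubini's theorem, it
gives no mass to $\Sigma_{-\tau}$ if $\epsilon$ is small. By \eqref{eq:CS},
\begin{equation}\label{eq:low}
 \langle\Pi_jw(-\tau),u(-\tau)\rangle\to0\qquad\text{for every }j.
\end{equation}

\emph{Step 3: high angular frequencies.}
Let $\Psi_J=1-\psi(\nu/J)$, where $\psi\in C_c^\infty(\R)$ is even, $0\le\psi\le1$,
and $\psi=1$ near $0$. Choose $g_1,g_2\in C^\infty(S)$ such that
\begin{itemize}
\item $g_2=1$ near the set of azimuths where $\F_+w(0)$ concentrates;
\item $g_1=1$ outside the $C\epsilon$-neighbourhoods of $\theta_0\pm\pi$;
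\item $\supp g_1$ misses $\supp g_2\pm\pi$.
\end{itemize}
On the circle, $e^{i\pi\nu}=e^{i\pi D_\theta}P_++e^{-i\pi D_\theta}P_-$, where the
projections $P_\pm$ on nonnegative and negative frequencies are pseudolocal. So
$g_1e^{i\pi\nu}g_2$ is compact on $L^2(S)$. Together with \eqref{eq:comm}, this
gives
\[
 \delta_J:=\|g_1e^{i\pi\nu}\Psi_Jg_2\|\to0\qquad\text{as }J\to\infty .
\]
By \eqref{eq:S}, $\limsup\|g_1\F_-\Psi_Jw(0)\|\le C\delta_J$. Lemma \ref{lem:far}
and Step 1 then show that, for small $\epsilon$, the measure of $\Psi_Jw(-\tau)$
has mass at most $C\delta_J^2$ outside $N_0$. By \eqref{eq:CS},
\[
 \limsup|\langle\Psi_Jw(-\tau),u(-\tau)\rangle|\le C\delta_J .
\]
Since $1-\Psi_J$ is a finite combination of the $\Pi_j$, we may add \eqref{eq:low}
and let $J\to\infty$. This contradicts \eqref{eq:pos}.
\end{proof}

We shall also use the time reversed form of Proposition \ref{pro:edge}. It says
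that an incoming ray in the support has a geometric continuation in the support,
provided \eqref{eq:NF} holds for the outgoing rays.

\begin{corollary}\label{cor:edge}
Let $\gamma$ be a segment in $\R\times C(S)$ which leaves the edge transversally
at $p$. Let $w$ be a model wave whose measure at time $0$ is carried by a compact
arc $I$ of $\gamma$, at distance less than $a$ from $p$. Then, for all but
countably many $T>a$, $\mu_{-T}$ is carried by the segments which precede $\gamma$
under rule \textup{(E)}.
\end{corollary}

\begin{proof}
By transport and conservation of mass, $\mu_t$ is carried by $I+t$ for $t\ge0$. A
ray which has left the edge never returns to it, so any such ray in any $\Sigma_t$
lies on $\gamma$. Thus the reversed Proposition \ref{pro:edge} applies at every
passage. Each point of $\Sigma_{-T}$ therefore starts a geometric ray which lies
in $I+t$ at large times $t$. Hence it belongs to a predecessor of $\gamma$.

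The operator $hD_z$ is conserved and concentrates at a value with $|\zeta|<1$, so
the oriented edges carry no mass. Lemma \ref{lem:seg}(ii) concludes the proof.
\end{proof}

\section{Passage through a vertex}

In this section the model is $C(Y)$. A segment is \emph{radial} if it lies over a
half-line from the vertex. In particular the oriented edges are radial. For
$y_+\in Y$ we put
\[
 \G(y_+)=\{y\in Y:(y,y_+)\in\G\},
\]
which is a closed set. The next result is proved by rescaling to the distance at
which a wave passes the vertex. At that scale it meets only edges.

\begin{proposition}\label{pro:link}
Let $\mathcal H$ be a Hilbert space. If a bounded sequence $b$ in
$L^2(Y;\mathcal H)$ concentrates at $y_+$, then $e^{i\pi\nu}b$ concentrates in
$\G(y_+)$.
\end{proposition}

\begin{proof}
Let $g:Y\to[0,1]$ be Lipschitz and vanish near $\G(y_+)$, and put
$d=\operatorname{dist}(\cdot,y_+)$. We must show that $ge^{i\pi\nu}b\to0$.

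\emph{Step 1: a single dyadic frequency.}
We claim that for each $\eta>0$ there is $k$ such that
\begin{equation}\label{eq:dyad}
 \|ge^{i\pi\nu}b\|^2\le\eta^2\|b\|^2+k^2\|db\|^2
 \quad\text{if }b=\one_{[L/2,2L]}(\nu)b,\ L\ge k .
\end{equation}
It suffices to prove this for scalar $b$. If it fails, we obtain a sequence
$h=1/L\to0$ and normalized functions $b_h$, with $h\nu\in[\frac12,2]$, which
concentrate at $y_+$ and satisfy $\|ge^{i\pi\nu}b_h\|\ge\eta$.

Let $\varphi_h(r)$ be a bump function of width $h^{1/2}$ about $r=1$, normalized
in $L^2(r^2dr)$, and define
\[
 w(0)=\F_+^{-1}(\varphi_hb_h),\qquad w(t)=U(t)w(0).
\]
We have $(r^2-1)\varphi_hb_h\to0$ and $(h^2H-h^2\nu^2)\varphi_hb_h\to0$. Hence
$w$ is a model wave, and $w(0)$ concentrates in $\{r\le2\}$. By Lemma
\ref{lem:far},
\begin{equation}\label{eq:out}
 w(t)\text{ concentrates within distance $2$ of the point $(t,y_+)$, for }t>0 .
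\end{equation}

The radial segments carry no mass. Indeed, $h\nu\ge\frac12$ gives
$\|r^{-1}w(t)\|\lesssim\|h\nabla w(t)\|\lesssim1$, so the mass in
$\{r\le2\delta\}$ is $O(\delta^2)$ at all times. By Lemma \ref{lem:seg}(i), the
mass on incoming or outgoing radial segments in any shell of thickness $\delta$ is
then $O(\delta^2)$. Sum over such shells and let $\delta\to0$.

By \eqref{eq:out}, a point of $\Sigma_t$ whose forward geodesic remains in $X_0$
has limiting direction $y_+$. By Lemma \ref{lem:rays}(iii), the outgoing form of
\eqref{eq:NF} therefore holds at every point of every edge. We apply the reversed
Proposition \ref{pro:edge} and Lemma \ref{lem:rays}(i). They show that each
nonradial point of $\Sigma_t$ starts a geometric ray which stays in the supports
and has limiting direction $y_+$. At time $0$ this ray lies in $\{r\le2\}$.

Now let $y$ belong to the support of the weak limit of $|e^{i\pi\nu}b_h|^2$. By
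\eqref{eq:S} and Lemma \ref{lem:far}, $w(-T)$ has positive limiting mass within
distance $3$ of $(T,y)$. Choose $T$ large and outside the exceptional set of Lemma
\ref{lem:seg}(ii). Then $\Sigma_{-T}$ contains a nonradial point within distance
$4$ of $(T,y)$. Continue it forward as above, and backward in any way that obeys
(E).

This complete ray misses the vertex and is within distance $2$ of it at time $0$.
So its projection to $Y$ moves by $O(1/T)$ before time $-T$. Its initial direction
is thus within $O(1/T)$ of $y$, and its final direction is $y_+$. Letting
$T\to\infty$ gives $y\in\G(y_+)$. Hence $ge^{i\pi\nu}b_h\to0$, a contradiction.

\emph{Step 2: summation.}
Take even functions $\psi_L=\psi(\nu/L)$, with $L$ dyadic,
$\supp\psi\cap\R_+\subset[\frac12,2]$ and $\sum\psi_L^2=1$. For $L_0\ge k$,
\eqref{eq:dyad} and two applications of \eqref{eq:comm} give
\[
 \Bigl(\sum_{L\ge L_0}\|\psi_Lge^{i\pi\nu}b\|^2\Bigr)^{1/2}
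 \le\eta\|b\|+k\|db\|+C(k+1)L_0^{-1}\|b\| .
\]
The finitely many remaining operators $\psi_Lge^{i\pi\nu}$ have finite rank on
$L^2(Y)$. Applied to a sequence concentrating at one point, they tend to zero.
Also $\|db\|\to0$. Pass to the limit along the sequence, then let $L_0\to\infty$
and $\eta\to0$.
\end{proof}

\begin{corollary}\label{cor:vertex}
Let $w$ be a model wave on $C(Y)$ with $w(0)$ supported in a fixed compact set.
Suppose that $\mu_0$ is carried by a compact arc $I\subset\{r<a\}$ of the outgoing
radial segment over $y_+$. Then, for all but countably many $T>a$, $\mu_{-T}$ is
carried by the incoming radial segments over $\G(y_+)$.
\end{corollary}

\begin{proof}
For $t\ge0$ the whole mass lies on $I+t$. By Lemma \ref{lem:far}, $\F_+w(0)$
concentrates at $(1,y_+)$. By \eqref{eq:S} and Proposition \ref{pro:link},
$\F_-w(0)$ concentrates in $\{1\}\times\G(y_+)$. Using Lemma \ref{lem:far} once
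more, we get
\begin{equation}\label{eq:in}
 w(-t)\text{ concentrates within distance $a$ of }\{t\}\times\G(y_+),
 \qquad t>0 .
\end{equation}

Next, $\|h\nabla w(0)\|^2-\|w(0)\|^2\to0$. Since $\mu_0$ is carried by $I$, we also
have $\liminf\|h\partial_rw(0)\|^2\ge\lim\|w(0)\|^2$. When $I$ lies on an edge,
this follows because $\partial_r$ and $\partial_z$ agree along the edge. Thus the
angular gradient tends to zero, that is, $h\nu w(0)\to0$. As $\nu$ is conserved,
nonradial segments carry no mass at any time.

By Lemma \ref{lem:seg}(ii), for all but countably many $T$ the measure $\mu_{-T}$
is carried by radial segments. Mass on an outgoing one would lie in $\{r\ge T\}$
at time $0$, which is impossible for $T>a$. Mass on the incoming ones is
transported backward to infinity, so by \eqref{eq:in} it lies over $\G(y_+)$.
\end{proof}

\section{Proof of Theorem \ref{the:3}: trapped quasimodes}

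Let $\mu$ be the measure of the wave $e^{-it/2h}u_h$. It does not depend on $t$,
and it vanishes over $\omega$. By Lemma \ref{lem:seg} it is carried by segments
and is invariant along them. Let $\Sigma$ be its support in $T^*X_0$. We must show
that $\mu=0$. By hypothesis, no geometric ray which is infinite in one direction
stays in $X\setminus\omega$.

\subsection{The support passes geometrically through edges}

A geodesic in $\Sigma$ avoids $\omega$. Followed backward, it must therefore reach
an edge or a vertex. By Lemma \ref{lem:rays}(ii), among the rays arriving at a
given point of an edge with a given $z$-velocity $\zeta\ne0$, only countably many
lie in $\Sigma$. So \eqref{eq:NF} holds near every passage with $\zeta\neq0$. By
Proposition \ref{pro:edge}, a ray in $\Sigma$ which leaves an edge at an angle
other than a right angle has a geometric predecessor in $\Sigma$.

Now take a ray in $\Sigma$ arriving at an edge with $\zeta=0$. Continue it
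backward within $\Sigma$, as long as it meets only edges, and never at a right
angle. By Lemma \ref{lem:rays}(i) and the hypothesis, this cannot go on forever.
So the ray reaches a vertex, or meets an edge at a right angle. By Lemma
\ref{lem:rays}(iv), only countably many directions at a given point have this
property. Hence \eqref{eq:NF} holds at all passages, and every ray in $\Sigma$
which leaves an edge has a geometric predecessor in $\Sigma$. By time reversal,
every ray in $\Sigma$ which reaches an edge has a geometric successor in $\Sigma$.

\subsection{The measure lives on countably many segments}

We can now continue any point of $\Sigma$ in both directions, within $\Sigma$,
until we meet a vertex. By the hypothesis this happens in finite time in both
directions. So every point of $\Sigma$ lies on a geometric ray which joins two
vertices and passes through edges only.

By Lemma \ref{lem:rays}(iv), such rays have countably many initial directions.
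Each is determined by its initial direction and a finite sequence of signs in rule
(E). Adding the finitely many oriented edges, we conclude that $\mu$ is carried by
countably many segments, each of finite length.

\subsection{Conclusion of the proof}

Call a segment \emph{charged} if it has positive $\mu$ measure. By invariance,
every arc of a charged segment has positive measure, so a charged segment avoids
$\omega$. We claim that a charged segment $\gamma$ has a charged predecessor under
rule (E) or (V).

Let $p$ be the starting point of $\gamma$. Let $a>0$ be small compared with the
radius of a model ball around $p$, and let $I$ be a compact arc of $\gamma$ at
distance less than $a$ from $p$. Lemma \ref{lem:pair}(ii) gives a model wave $w$
with measure $\one_I\mu$ at time $0$, such that
$\langle w(0),u(0)\rangle\to\mu(I)>0$. By Lemma \ref{lem:speed}, $w$ stays in the
model ball for $-2a\le t\le0$. Hence Lemma \ref{lem:pair}(i) gives
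\[
 \langle w(-T),u(-T)\rangle\to\mu(I)>0,\qquad a<T<2a .
\]
For a suitable such $T$, the measure of $w(-T)$ is carried by the predecessors of
$\gamma$. This is Corollary \ref{cor:edge} if $p$ lies on an edge, and Corollary
\ref{cor:vertex} if $p$ is a vertex. By \eqref{eq:CS}, the union of these
predecessors has positive $\mu$ measure. Since $\mu$ is carried by countably many
segments, one of them is charged. This proves the claim.

If $\mu\ne0$, there is a charged segment. Applying the claim repeatedly, we obtain
a geometric ray made of infinitely many charged segments. By Lemma
\ref{lem:rays}(i) it has infinite length, and it avoids $\omega$. This contradicts
the hypothesis. Hence $\mu=0$, which means that $u_h\to0$ in $L^2_{loc}(X)$. \qed

\section{Proof of Theorems \ref{the:1}, \ref{the:2}: resolvent and control estimates}

\subsection{Proof of Theorem \ref{the:2}}

If the estimate fails, there are $h=1/\lambda\to0$ and $u_h\in D(H)$ with
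$\|u_h\|=1$, $\|(h^2H-1)u_h\|=o(h)$ and $\|u_h\|_{L^2(\omega)}\to0$. Their odd or
even extensions to $X$ contradict Theorem \ref{the:3}. \qed

\subsection{Proof of Theorem \ref{the:1}}

For $\lambda$ in a compact subset of $(0,\infty)$, the bound follows from the
limiting absorption principle \cite{Wi}. Suppose that it fails as
$\lambda=1/h\to\infty$. Choose $R$ so that the ball $B_R$ contains
$\partial\Omega$ and $\supp\chi$. Then there are outgoing solutions of
$(h^2H-1)u_h=f_h$ with
\[
 \supp f_h\subset B_R,\qquad\|f_h\|=o(h),\qquad
 \|u_h\|_{L^2(\Omega\cap B_{R+1})}=1 .
\]

Let $\beta\in C_c^\infty(B_{R+1})$ equal one near $\overline{B_R}$. Then
$(1-\beta)u_h$ is the free outgoing resolvent applied to $h^2[\Delta,\beta]u_h$,
which is $O(h)$ in $L^2$ and supported in $B_{R+1}$. For the free resolvent it is
known \cite{Bu} that such a sequence is locally bounded in $L^2$, and that its
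defect measure is carried by the forward flow-out of the support of the source. So
$u_h$ is bounded in $L^2_{loc}$, and $x\cdot\xi>0$ on the support of its measure
$\mu$ over $\{|x|>R+2\}$.

Let $\varphi\in C_c^\infty(\R^3)$ be radially nonincreasing and equal to one on
$B_{R+2}$. Then
\[
 0=\lim h^{-1}\operatorname{Im}\langle f_h,\varphi u_h\rangle
 =\lim\operatorname{Im}\int h\nabla u_h\cdot\nabla\varphi\,\overline{u_h}\,dx
 =\int\xi\cdot\nabla\varphi\,d\mu .
\]
The last integrand has a strict sign wherever $\nabla\varphi\ne0$. Varying
$\varphi$, we find that $\mu$ vanishes over $\{|x|>R+2\}$. Since $\Omega$ is
nontrapping, Theorem \ref{the:3} applies, with $\omega$ the preimage of this set
in $X$. It contradicts the normalization of $u_h$. \qed

\subsection{Proof of Corollary \ref{cor:1}}

Let $E$ be the spectral resolution of $H$. Stone's formula and \eqref{eq:res} give
$\|\chi E'(\sigma)\bar\chi\|\lesssim\sigma^{-1/2}$ for $\sigma\ge1$. Thus, on this
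part of the spectrum, $\chi H^{1/4}$ has a bounded spectral density with respect
to $H$, and $\chi$ has a bounded spectral density with respect to $\sqrt H$. By
Kato's characterization of smooth operators \cite{Ka}, these are the two
estimates claimed. \qed

\subsection{Proof of Proposition \ref{pro:ex}}

Let $n$ denote the unit normal to a face, pointing into $\Omega$. A reflection
replaces a velocity $\xi$ with $\xi\cdot n\le0$ by $\xi-2(\xi\cdot n)n$. In
$\overline\Omega$, a passage through an edge or a vertex $p$ is a finite
composition of such reflections in faces through $p$, or a limit of such
compositions.

If the obstacle is starshaped about the origin, then $x\cdot n\ge0$ on each face.
Hence $x\cdot\xi$ does not decrease at reflections or passages. Between them its
derivative is $1$. So $x\cdot\xi\to\infty$, and the ray is unbounded.

Outside a convex polyhedron, a ray which has undergone a nontrivial reflection
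moves away from a supporting plane. This applies also to the tangent cones. So in
one encounter with a cube, the velocity either is unchanged or has one component
reversed. A ray going from $[-2,-1]^3$ to $[1,2]^3$ has all three components
positive, and a ray going back has all three negative. No geometric ray can
therefore return to a cube after visiting the other one, and all rays escape. \qed

\end{document}
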